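\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{que}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\trho}{\tilde\rho}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\crit}{crit}

\title[Universality for products of local random matrices]{Universality of the critical singular value statistics for products of local random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Products of random matrices, Lyapunov exponents, universality, monitored quantum circuits}

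\begin{document}

\begin{abstract}
The largest singular values of a product of $M$ complex Ginibre matrices of size $N$ converge to a critical point process when $M/N\to\gamma\in(0,\infty)$. The same process is conjectured to govern generic non-unitary many-body dynamics, where each factor is built from local gates and contains only $O(\log N)$ random variables. We prove this for brickwork circuits on a chain of $L\to\infty$ sites whose local dimension $q$ is large but fixed, so that $N=q^L$. For independent Ginibre gates there is a time scale $N_*$, exponential in $L$, such that the normalized singular values converge to those of the critical process when $M/N_*\to\gamma$. For monitored circuits sampled by the Born rule we prove convergence to the size-biased critical process, for a general class of gates that includes Haar unitaries followed by measurements at a constant rate per site. The proof combines a Peierls expansion with the observation that a wide circuit contains, by chance, a large Haar gate.
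\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Lyapunov exponents}

The growth of a product
\begin{equation}\label{product}
\Pi_M=X_M\cdots X_2X_1
\end{equation}
of random $N\times N$ matrices is described by its singular values $s_1\ge s_2\ge\cdots$, or by the finite-time Lyapunov exponents $\lambda_{j,M}=M^{-1}\log s_j$. For fixed $N$ and large $M$ these belong to the theory of Furstenberg, Kesten and Oseledets. For fixed $M$ and large $N$ they belong to random matrix theory.

Liu, Wang and Wang \cite{LWW}, and independently Akemann, Burda and Kieburg \cite{ABK}, found the regime that joins the two. For $\gamma>0$ put
\begin{equation}\label{kernel}
K_{\crit}(x,y;\gamma)=\int_{1-i\infty}^{1+i\infty}\frac{ds}{2\pi i}\oint\frac{dt}{2\pi i}\,\frac1{s-t}\,\frac{\Gamma(t)}{\Gamma(s)}\,\frac{e^{\gamma s^2/2-ys}}{e^{\gamma t^2/2-xt}},
\end{equation}
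where the $t$-contour lies in $\{\operatorname{Re}t<1\}$ and winds positively around $0,-1,-2,\dots$. Suppose that all entries of the factors are independent standard complex Gaussians and that $M/N\to\gamma$. By \cite[Theorem 1.2]{LWW}, the points
\begin{equation}\label{ginibre}
\log s_j^2-(M+1)\Big(\log N-\frac1{2N}\Big)
\end{equation}
form a determinantal process whose kernel converges locally uniformly to \eqref{kernel}. We call the limit $\xi_1>\xi_2>\cdots$ the \emph{critical process}. It interpolates between Tracy--Widom statistics at small $\gamma$ and Gaussian statistics at large $\gamma$.

\subsection{Universality}

The critical process is expected to occur for many long products of large matrices. Ahn \cite{Ahn} obtained it for a broad class of unitarily invariant factors. For factors with independent entries, Hanin and Nica \cite{HN} proved universality of the norm of $\Pi_Mv$, and Hanin and Jiang \cite{HJ} proved universality of the global law. Related results for transfer matrices and band matrices with large Gaussian blocks are in \cite{Drogin,GR}. In these models each factor is of mean-field type, with of order $N^2$ random parameters.

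The products that arise in many-body physics are very different. They act on $L$ sites of a fixed dimension $q$, so that $N=q^L$, and each factor consists of $O(L)$ gates acting on neighbouring sites. Examples are transfer matrices of random tensor networks \cite{Hayden} and evolution operators of quantum circuits subject to measurements. When the measurements are weak enough, the normalized operator $\Pi_M\Pi_M^*$ is expected to remain mixed for a time exponential in $L$ \cite{CBQA,GH}. Mean-field models of its eventual purification were studied in \cite{FHH,BSC}.

De Luca, Liu, Nahum and Zhou \cite{DLNZ} predicted, by a replica argument, that locality is forgotten on the purification time scale. According to their conjecture the normalized singular values behave like those of a product of Ginibre matrices, and the model enters through a single time scale. There are two universality classes, one for independent factors and one for factors sampled by the Born rule. See also \cite{HMHH} for related work in physics.

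We prove the conjecture in both classes for one-dimensional circuits with large fixed $q$. We know of no earlier rigorous derivation of the critical process for a product of local gates of bounded dimension.

\subsection{Main results}

Let $N=q^L$ and $\C^N=(\C^q)^{\otimes L}$. A \emph{gate} is a random operator $G$ on $\C^q\otimes\C^q$ with $\E\tr G^*G=q^2$. Under the measure $\PP_0$, the factors in \eqref{product} are independent copies of
\begin{equation}\label{brick}
X=\prod_{x\text{ even}}G_x\ \prod_{x\text{ odd}}G_x ,
\end{equation}
where $G_1,\dots,G_{L-1}$ are independent copies of $G$, and $G_x$ acts on the sites $x,x+1$. \emph{The dimension $q$ and the law of $G$ stay fixed as $L\to\infty$.} We study the sequence
\[
p(\Pi_M)=(p_1,p_2,\dots),\qquad p_j=\frac{s_j^2}{s_1^2+\dots+s_N^2},
\]
padded with zeros.

\begin{thm}[Independent factors]\label{thm:iid}
There are absolute constants $q_0,c,C>0$ with the following property. Fix $q\ge q_0$, and let $G$ have independent centred complex Gaussian entries of variance $q^{-2}$. There are numbers $N_*=N_*(L)\in[N^c,N^C]$ such that, whenever $L\to\infty$ and $M/N_*\to\gamma\in(0,\infty)$,
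\begin{equation}\label{main}
p(\Pi_M)\longrightarrow\bigg(\frac{e^{\xi_j}}{\sum_ie^{\xi_i}}\bigg)_{j\ge1}\qquad\text{in law in }\ell^1,
\end{equation}
where $\xi$ is the critical process with parameter $\gamma$. In particular, the gaps $2M(\lambda_{1,M}-\lambda_{j,M})$ converge jointly in law to $\xi_1-\xi_j$.
\end{thm}

Our second theorem allows general gates. We regard $T=qG$ as a tensor with four legs of dimension $q$.

\begin{defn*}
A gate is \emph{$k$-admissible} if it has the following properties.
\begin{itemize}
\item[(A1)] Its law is invariant under $G\mapsto(u\otimes u')GU$ for $u,u'\in U(q)$ and $U\in U(q^2)$.
\item[(A2)] The support of its law contains a nonzero multiple of the identity, and $G^*G$ is not almost surely a multiple of the identity.
\item[(A3)] If any three legs of $T$ are contracted with a deterministic unit vector $\phi\in(\C^q)^{\otimes3}$, giving a vector $T\phi\in\C^q$, then $\zeta=|T\phi|^2/q$ satisfies
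\[
\|\zeta-1\|_{L^k}\le q^{-1/5},\qquad\|1/\zeta\|_{L^k}\le2 .
\]
\end{itemize}
\end{defn*}

By (A1) we have $\E\, G^*G=I$, so the densities
\begin{equation}\label{born}
d\PP_1=N^{-1}\tr(\Pi_M^*\Pi_M)\,d\PP_0
\end{equation}
are consistent in $M$. The measure $\PP_1$ is the Born rule for a system started in the maximally mixed state, and $p(\Pi_M)$ is the spectrum of its state at time $M$.

\begin{thm}[Born rule]\label{thm:born}
There are absolute constants $k,q_0,c,C>0$ with the following property. Fix $q\ge q_0$ and a $k$-admissible gate. There are numbers $N_*=N_*(L)\in[N^c,N^C]$ such that, whenever $L\to\infty$ and $M/N_*\to\gamma\in(0,\infty)$, the convergence \eqref{main} holds under $\PP_1$, with the law of $\xi$ reweighted by the probability density $e^{-\gamma/2}\sum_ie^{\xi_i}$.
\end{thm}

In particular, the purity and all R\'enyi entropies of index greater than one have limit laws that do not depend on the gate.

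The main example is a monitored Haar circuit. Take nonzero $q\times q$ Kraus operators $B_1,\dots,B_r$, not all multiples of unitaries, with
\begin{equation}\label{kraus}
\sum_oB_o^*B_o=I,\qquad\|B_o\|_{\rm op}^2\le q^{-1/2}\tr B_o^*B_o .
\end{equation}
This allows weak measurements, and projective measurements whose projections have rank at least $\sqrt q$. If a site is a block of qubits, as in \cite{CBQA}, one may thus measure up to half of them. After each Haar gate $U$, measure each of its two sites independently with probability $p\in(0,1)$. The corresponding gate is $G=(A\otimes A')U$, where $A$ and $A'$ are independent copies of $uBu'$. Here $u,u'$ are Haar on $U(q)$, and $B$ equals $I$ with probability $1-p$ and $B_o/\sqrt{w_o}$ with probability $pw_o$, where $w_o=q^{-1}\tr B_o^*B_o$. The rotations $u,u'$ are absorbed by the neighbouring Haar gates and do not change the law of the singular values.

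\begin{prop}\label{prop:examples}
For each $k$ and all $q\ge q_0(k)$, the Ginibre gate and all monitored Haar gates satisfying \eqref{kraus} are $k$-admissible.
\end{prop}

\begin{rem}
The number of non-unitary gates in each factor is proportional to $L$, and the number of factors is exponential in $L$. We compute no moments of the whole product, and we obtain no formula for $N_*$. It is defined through the time needed for the purity to reach a small level.
\end{rem}

\begin{rem}
Several ideas in the proof have earlier sources. McGinley, Ho and Malz \cite{MHM} bounded measurement-induced entanglement by splitting each local operation into its mean and a remainder, and summing over domain walls. Our Lemma~\ref{lem:peierls} applies such a splitting to two copies of the network, in the spirit of disagreement percolation \cite{BM}, and controls high moments of normalized quantities. Recovering singular values from a small random sample goes back at least to the ideas used in \cite{TV}. Diffusion limits for Gram matrices appear in \cite{LNR}, and the martingale of Section~\ref{sec:bornbound} is that of \cite{MK}. The step that produces the Gaussian law is Proposition~\ref{prop:glue}.
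\end{rem}

Section~\ref{sec:proofs} contains the proofs. Section~\ref{sec:discuss} treats the two off-critical regimes and lists what remains open.

\section{Proofs of main theorems}\label{sec:proofs}

We write $|A|$ for the Hilbert--Schmidt norm and $\|\cdot\|_r$ for the $L^r$ norm of a random variable. A \emph{state} is a positive semidefinite matrix of trace one. For a matrix $A\ne0$, put
\[
[A]=A^*A/|A|^2,\qquad P(A)=\tr\big([A]^2\big).
\]
Thus $p(A)$ is the spectrum of $[A]$, and $P(A)$ is its purity. We also put $\Pi_{t',t}=X_{t'}\cdots X_{t+1}$. Constants $c,C$ without subscripts are absolute.

The gate is $k$-admissible, where $k$ is a large multiple of $8$ fixed in Proposition~\ref{prop:time}, and $q\ge q_0(k)$. We treat the measures $\PP_\nu$, $\nu\in\{0,1\}$, together.

\subsection{Proofs of Theorems \ref{thm:iid} and \ref{thm:born}}

We observe the product through an $N\times d$ matrix $V$, where $d$ is fixed. Under $\PP_0$, this matrix is independent of the circuit and has independent standard complex Gaussian entries. We extend $\PP_1$ by giving it the density $|\Pi_tV|^2/(Nd)$ on $\sigma(V,X_1,\dots,X_t)$. Integrating out $V$ recovers \eqref{born}.

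Property (A1) gives
\begin{equation}\label{depol}
\E_0[XAX^*]=\E_0[X^*AX]=N^{-1}(\tr A)\,I .
\end{equation}
Hence the sequence of factors is stationary under $\PP_\nu$. Moreover, if at least one factor is skipped after a bounded stopping time, the remaining sequence is independent of the past and again has law $\PP_\nu$.

For an $N\times N$ state $\omega$, define a Markov kernel on $d\times d$ states by
\begin{equation}\label{markov}
\cK_\omega F(y)=\E\big[(\tr Y)^\nu F(Y/\tr Y)\big],\qquad Y=y^{1/2}V^*\omega Vy^{1/2},
\end{equation}
with $V$ standard Gaussian. It depends only on the spectrum of $\omega$. The variable $\tr Y$ is a convex combination of standard exponentials, so
\begin{equation}\label{trY}
\E(\tr Y)^2\le2,\qquad\E(\tr Y)^{-1/2}\le\sqrt\pi .
\end{equation}
It follows that the kernels $\cK_\omega$, as $\omega$ and $N$ vary, map a bounded equicontinuous family of functions into another such family.

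The theorems rest on three propositions. The first says that a single factor has little effect.

\begin{prop}\label{prop:slow}
Under $\PP_\nu$, we have $P(\Pi_L)\to0$ in probability. Moreover, for large $L$ and all $t\ge0$ and $t'\ge t+L$, each of the quantities
\begin{equation}\label{slow}
\big|[\Pi_{t'+1,t}]-[\Pi_{t',t}]\big|,\qquad\big|[\Pi_{t'+1,t}^*]-[\Pi_{t'+1,t+1}^*]\big|,\qquad\big|[\Pi_{t'+1}V]-[\Pi_{t'}V]\big|
\end{equation}
exceeds $N^{-1/200}$ with probability at most $N^{-k/1500}$.
\end{prop}

The second says that $3L$ factors placed between two matrices act like one Ginibre matrix.

\begin{prop}\label{prop:glue}
For each $L$, let $a$ and $b$ be nonzero deterministic matrices of sizes $N\times d$ and $N\times N$. Let $\Q$ be the law of $X_1,\dots,X_{3L}$ whose density with respect to $\PP_0$ is proportional to $|b\,\Pi_{3L}\,a|^{2\nu}$. Suppose that, in $\Q$-probability,
\begin{equation}\label{gluehyp}
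\max_{0\le t\le3L}\Big(\big|[\Pi_ta]-[a]\big|+\big|[(b\,\Pi_{3L,t})^*]-[b^*]\big|\Big)\to0 .
\end{equation}
Then $\E_\Q F([b\,\Pi_{3L}\,a])-\cK_{[b]}F([a])\to0$ for every continuous $F$.
\end{prop}

The third says that purification begins before the exceptional events of Proposition~\ref{prop:slow} have time to occur. Define
\[
\tau_\epsilon=\min\{t\ge L:P(\Pi_t)\ge\epsilon\},\qquad t_\epsilon=\min\{t:\PP_\nu(\tau_\epsilon\le t)\ge1/4\}.
\]

\begin{prop}\label{prop:time}
There are absolute constants $\epsilon_0>0$ and $C_1\in\mathbb N$ such that the following holds with $k=4000(C_1+1)$. If $\nu=1$, or if the gate is Ginibre, then $t_\epsilon\le N^{C_1}$ for all $\epsilon\le\epsilon_0$ and all large $L$.
\end{prop}

We also need three facts about Gaussian matrices. They are proved at the end of this subsection.

\begin{claim}\label{cl:sketch}
Let $A\ne0$, and let $V$ have density proportional to $|AV|^{2\nu}$ with respect to the Gaussian law. Then $|p(AV)-p(A)|\to0$ in probability as $d\to\infty$, uniformly in $A$ and $N$.
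\end{claim}

Let $H$ be a Hermitian $d\times d$ Brownian motion with $\E|H_{ij}(1)|^2=1$. Let $R_\gamma$ be the invertible matrix solving
\begin{equation}\label{sde}
\mathrm dR=\tfrac12(\mathrm dH)R-\tfrac d8R\,\mathrm d\gamma,\qquad R_0=I,
\end{equation}
and put $\mu_\gamma(F)=\E\big[(|R_\gamma|^2/d)^\nu F([R_\gamma])\big]$.

\begin{claim}\label{cl:clt}
Consider a triangular array of states $\omega_1,\dots,\omega_m$ with $\max_i\tr\omega_i^2\to0$ and $\sum_i\tr\omega_i^2\to\gamma\in[0,\infty)$. Let $V_i$ be independent standard Gaussian matrices. Then
\[
(V_m^*\omega_mV_m)^{1/2}\cdots(V_1^*\omega_1V_1)^{1/2}\to R_\gamma
\]
in law, and $\cK_{\omega_1}\cdots\cK_{\omega_m}F(I/d)\to\mu_\gamma(F)$ for continuous $F$.
\end{claim}

\begin{claim}\label{cl:ginibre}
The critical process has infinitely many points, and $\E\sum_ie^{\xi_i}=e^{\gamma/2}$. For a product of $M$ Ginibre matrices of size $n$ with $M/n\to\gamma$, the convergence \eqref{main} holds. If the product is reweighted by its squared Hilbert--Schmidt norm, it holds with the reweighting of Theorem~\ref{thm:born}.
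\end{claim}

\begin{proof}[Proofs of Theorems \ref{thm:iid} and \ref{thm:born}]
By Proposition~\ref{prop:examples}, the Ginibre gate is admissible. Let $\mathcal G$ be the event that all the quantities \eqref{slow} with $t'\le N^{C_1+1}$ are at most $N^{-1/200}$. A union bound gives $\PP_\nu(\mathcal G)\to1$.

\emph{Step 1: the clock.} Fix $\epsilon\le\epsilon_0$. On $\mathcal G$, the function $t\mapsto P(\Pi_t)^{1/2}$ has increments at most $N^{-1/200}$ after time $L$, and it is $o(1)$ in probability at time $L$. Thus $t_\epsilon\ge N^{1/300}$ for large $L$. Also, for $\tau=\min(\tau_\epsilon,t_\epsilon)$, we have $P(\Pi_\tau)\le\epsilon+o(1)$ with probability tending to one. Put $\bar\tau=\E_\nu\tau$ and $\bar P=\E_\nu P(\Pi_\tau)$. The definition of $t_\epsilon$ gives
\begin{equation}\label{clock}
\tau\le t_\epsilon\le\tfrac43\bar\tau,\qquad\epsilon/4\le\bar P\le\epsilon+o(1).
\end{equation}
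Set $N_\epsilon=\bar\tau/\bar P$.

Cut the sequence of factors into \emph{blocks} separated by \emph{buffers}. The first block ends at time $\tau$. It is followed by a buffer of $3L$ factors, after which the rule defining $\tau$ starts afresh, and so on. By \eqref{depol} the blocks are independent and identically distributed under $\PP_\nu$.

Fix $j\ge1$ and let $L\le M\le jN_\epsilon$. Then $M\le N^{C_1+1}$ for large $L$. Truncate the decomposition at time $M$. If the truncation falls in a buffer, or leaves a last block of fewer than $L$ factors, discard everything after the preceding block. On $\mathcal G$ this changes $[\Pi_MV]$ by at most $4LN^{-1/200}$. Let $b_1,\dots,b_m$ be the products over the remaining blocks.

By \eqref{clock}, the length and the purity of a block have standard deviations at most $C$ times their means. The buffers are negligible compared with $\bar\tau$. Chebyshev's inequality therefore shows that $m\le C_j/\epsilon$ with probability tending to one, and that
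\begin{equation}\label{lln}
\max_{i\le m}P(b_i)\to0,\qquad\sum_{i\le m}P(b_i)-M/N_\epsilon\to0
\end{equation}
in probability. Here first $L\to\infty$ and then $\epsilon\to0$, uniformly in $M$.

\emph{Step 2: gluing the blocks.} Condition on all factors up to time $M$ that lie in blocks. Under $\PP_0$ the buffers still consist of independent gates. Under $\PP_1$, formula \eqref{depol} lets us integrate out the buffers from the last to the first. Hence, for both values of $\nu$, the matrix $V$ has conditional density proportional to $|b_1V|^{2\nu}$. So $[b_1V]$ is obtained from $I/d$ by the kernel $\cK_{[b_1]}$. Given also $V$ and the earlier buffers, the buffer preceding $b_i$ has the law $\Q$ of Proposition~\ref{prop:glue}, with $b=b_i$ and with $a$ equal to the preceding product applied to $V$.

On $\mathcal G$, the maximum in \eqref{gluehyp} is at most $6LN^{-1/200}$. Thus Proposition~\ref{prop:glue} applies outside a set of conditionings whose probability tends to zero. For fixed $\epsilon$ we use it a bounded number of times, with test functions from a fixed equicontinuous family. The conditional expectation of $F([\Pi_MV])$ is therefore
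\[
\cK_{[b_1]}\cdots\cK_{[b_m]}F(I/d)+o(1)
\]
in probability. By \eqref{lln} and Claim~\ref{cl:clt},
\[
\lim_{\epsilon\to0}\limsup_{L\to\infty}\sup_{L\le M\le jN_\epsilon}\big|\E_\nu F([\Pi_MV])-\mu_{M/N_\epsilon}(F)\big|=0 .
\]
The number $N_\epsilon$ does not depend on $d$, $F$ or $j$. A diagonal argument gives a sequence $\epsilon(L)\to0$ such that $N_*=N_{\epsilon(L)}$ lies in $[N^{1/300},N^{C_1+1}]$ for large $L$, and
\begin{equation}\label{sketchlimit}
\E_\nu F([\Pi_MV])\to\mu_\gamma(F)\qquad\text{if }M\ge L\text{ and }M/N_*\to\gamma\in[0,\infty),
\end{equation}
for every $d$ and every continuous $F$.

\emph{Step 3: the limit.} For a product of $M'$ Ginibre matrices of size $n$, the normalized Gram matrix of the sample is obtained from $I/d$ by exactly $M'+1$ steps of $\cK_{I/n}$. If $M'/n\to\gamma$, it has the same limit $\mu_\gamma$, by Claim~\ref{cl:clt}. Now let $d\to\infty$ and apply Claim~\ref{cl:sketch} to both products. With Claim~\ref{cl:ginibre}, this gives \eqref{main} in $\ell^2$. The topologies of $\ell^1$ and $\ell^2$ agree on nonnegative sequences of sum one, so the theorems follow.
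\end{proof}

\begin{proof}[Proof of Claim \ref{cl:sketch}]
Let $\omega=[A]$. For Gaussian $V$,
\[
\E\big|d^{-1}\omega^{1/2}VV^*\omega^{1/2}-\omega\big|^2=1/d,\qquad\operatorname{Var}\big(d^{-1}\tr V^*\omega V\big)\le1/d .
\]
The Hoffman--Wielandt inequality proves the claim for $\nu=0$. For $\nu=1$ it follows because the density has second moment at most $2$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:clt}]
The matrices $D_i=V_i^*\omega_iV_i-I$ are independent and centred. They have the covariance of $H(\tr\omega_i^2)$, and $\E|D_i|^3\le C_d(\tr\omega_i^2)^{3/2}$. Since
\[
(I+D)^{1/2}=I+D/2-D^2/8+O(|D|^3),
\]
the diffusion approximation for Markov chains \cite[Section 11.2]{SV} shows that the product $R$ converges to $R_\gamma$. By polar decomposition and the unitary invariance of each $D_i$,
\[
\cK_{\omega_1}\cdots\cK_{\omega_m}F(I/d)=\E\big[(|R|^2/d)^\nu F([R])\big].
\]
The bound $\E(|R|^2/d)^2\le\prod_i(1+\tr\omega_i^2)$ allows us to pass to the limit.
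\end{proof}

\begin{proof}[Proof of Claim \ref{cl:ginibre}]
Take the residues at $t=-j$ in \eqref{kernel} and put $z=s+j$. This gives
\[
e^xK_{\crit}(x,x;\gamma)=\sum_{j\ge0}\int_{1-i\infty}^{1+i\infty}e^{-x(z-1)}h_j(z)\frac{dz}{2\pi i},\qquad h_j(z)=\frac{(-1)^je^{\gamma z^2/2-\gamma jz}}{j!\,z\,\Gamma(z-j)} .
\]
For $|\operatorname{Re}z-1|\le\frac12$ and $y=\operatorname{Im}z$, the reflection formula gives $|h_j(z)|\le C_\gamma e^{-\gamma j/2-\gamma y^2/2+\pi|y|}$. Fourier inversion now yields
\[
\int e^xK_{\crit}(x,x;\gamma)\,dx=\sum_jh_j(1)=e^{\gamma/2}.
\]

Let $\xi^{(n)}$ denote the points \eqref{ginibre} for matrices of size $n$. Since $\E|\Pi_M|^2=n^{M+1}$, we have $\E\sum_ie^{\xi_i^{(n)}}\to e^{\gamma/2}$. By Scheff\'e's lemma, the points outside a large compact set contribute uniformly little to this mean. Thus $(e^{\xi_i^{(n)}})_i\to(e^{\xi_i})_i$ in law in $\ell^1$, and the sums are uniformly integrable.

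It follows that $n^{-M-1}V^*\Pi_M^*\Pi_MV$ converges to $e^{-\gamma/2}\sum_ie^{\xi_i}g_ig_i^*$, with independent standard Gaussian vectors $g_i\in\C^d$. By Claim~\ref{cl:clt} it also converges to the invertible matrix $R_\gamma^*R_\gamma$. So there are at least $d$ points, for every $d$. We may therefore divide by the sum, and reweight by it.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slow}}

We use the language of tensor networks. A \emph{network} consists of independent gates $T_v=qG_v$ and some deterministic tensors, with some pairs of legs contracted. Contraction produces a vector $\Psi$ indexed by the remaining legs. Each of these legs is declared either \emph{kept} or \emph{traced}. Let $\trho$ be the partial trace of $\Psi\Psi^*$ over the traced legs, and put
\[
Z=\tr\trho,\qquad\rho=\trho/Z .
\]
A subscript on $\rho$ or $\trho$ denotes a marginal.

The operator $\trho$ is multilinear in the operators $\Phi_v=T_vT_v^*$ on $(\C^q)^{\otimes4}$. The law of $T_v$ is invariant under $U(q)^4$, so $\E\Phi_v=I$. We shall use two consequences repeatedly. First, replacing $\Phi_v$ by $I$ deletes the gate $v$ and traces the legs that were contracted with it. Second, if a leg $e$ of $v$ is traced, then $\trho$ depends on $\Phi_v$ only through
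\begin{equation}\label{theta}
q^{-1}\tr_e\Phi_v=I+\theta_v .
\end{equation}
For a unit vector $\phi$, the number $\phi^*(I+\theta_v)\phi$ is one of the variables $\zeta$ in (A3).

For a set $S$ of gates, let $\E_S$ and $\|\cdot\|_{r,S}$ refer to integration over these gates only, and put $Z_S=\E_SZ$. We call $S$ \emph{anchored} if each of its gates is joined within $S$ to a gate with a traced leg.

\begin{lem}\label{lem:moments}
\begin{enumerate}
\item If $S$ is anchored and $Z_S>0$, then $\|(Z/Z_S)^{\pm1}\|_{k,S}\le2^{|S|}$.
\item Let $O,Q$ be disjoint sets of gates. Suppose that each gate in $O$ has a leg that is traced or leads to $Q$. Let $\trho[O,Q]$ be obtained by replacing $\Phi_v$ by $\Phi_v-I$ on $O$, and by $I$ on $Q$. Then
\[
\big\|\,|\trho[O,Q]|\,\big\|_{k,O}\le q^{-|O|/6}Z_{O\cup Q}.
\]
\end{enumerate}
\end{lem}

Part (1) shows that the normalizations used in this paper are almost surely positive when the network has a traced leg. If it has none, first delete one gate, and then use that a gate almost surely avoids any given proper subspace, by (A1).

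We now describe the setting of the main estimate. A \emph{slab} consists of $L$ consecutive factors and the first few gates, possibly none, of the next factor. A \emph{hole} is a set of $h\ge1$ consecutive output legs of the slab, which are traced. A nonzero deterministic tensor $a$ is attached to the $L$ input legs, and its other legs, denoted $\cA$, are kept. A nonzero deterministic tensor $b$ is attached to the output legs outside the hole. Some of its other legs, denoted $\cB$, are kept, and the rest are traced. Primes refer to the same network with $b$ replaced by another such tensor $b'$.

A function $w\ge0$ of the gates of the slab, with $0<\E w<\infty$, is \emph{tame} if $\|w\|_{2,S}\le\Lambda^{|S|}\E_Sw$ for every anchored $S$. Here $\Lambda\ge2$ is an absolute constant, fixed in Section~\ref{sec:iidbound}. By Lemma~\ref{lem:moments}, the functions $1$ and $Z$ are tame. We write $\|\cdot\|_{r;w}$ for the $L^r$ norm under the probability density $w/\E w$.

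\begin{lem}\label{lem:peierls}
For every tame $w$,
\begin{equation}\label{decouple}
\big\|\,|\rho_{\cA\cB}-\rho'_\cA\otimes\rho_\cB|\,\big\|_{k/8;w}\le q^{-h/30}.
\end{equation}
If $h=L$ and $a$ is the identity matrix, then also $\big\|\,|\rho_\cA|\,\big\|_{k/8;w}\le q^{-L/30}$. The same statements hold with inputs and outputs interchanged.
\end{lem}

When $\Psi$ is a matrix $A$, we identify its column legs with the dual space, so that its two marginals are $[A]$ and $[A^*]$.

\begin{proof}[Proof of Proposition \ref{prop:slow}]
The statement about $P(\Pi_L)$ is the second assertion of Lemma~\ref{lem:peierls} with $w=Z^\nu$.

For the first quantity in \eqref{slow}, apply the gates of $X_{t'+1}$ one at a time. When the gate $G$ is about to be applied, take the slab formed by $X_{t'-L+1},\dots,X_{t'}$ and the gates already applied. Put $a=\Pi_{t'-L,t}$. Choose a hole of at least $L/3$ legs not touched by $G$. Let $b$ apply $G$, let $b'$ be the identity, and trace all their outputs. Given $a$ and $G$, the slab has density proportional to $Z^\nu$. By \eqref{decouple} and Markov's inequality, applying $G$ changes the state by more than $N^{-1/180}$ with probability at most $N^{-k/1440}$. Summing over the $L-1$ gates gives the bound.

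For the third quantity take $a=\Pi_{t'-L}V$. For the second, interchange inputs and outputs.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:moments}}

(1) Order $S$ as $v_1,v_2,\dots$ so that each $v_j$ has a leg that is traced or leads to an earlier gate. Put $S_j=\{v_1,\dots,v_j\}$. By \eqref{theta},
\[
Z_{S_{j-1}}/Z_{S_j}=\tr\big(\varrho_j(I+\theta_{v_j})\big),
\]
where the state $\varrho_j$ does not depend on the gates in $S_j$. This ratio is a convex combination of variables $\zeta$. By (A3) and convexity, the ratio and its inverse have $L^k$ norm at most $2$ with respect to $v_j$. Multiply the ratios and integrate over $v_1$, then $v_2$, and so on.

(2) We first bound the operator $\E\,\theta_v^{\otimes k}$. It commutes with the action of $U(q)^3$. By Schur--Weyl duality it is a linear combination of the $(k!)^3$ operators that permute the $k$ copies of each of the three legs. For $q\ge k$, these operators send the basis vector $\bigotimes_{r=1}^k(e_r\otimes e_r\otimes e_r)$ to distinct basis vectors. So each coefficient is the expectation of a product of $k$ entries of $\theta_v$. By (A3) and polarization, each entry has $L^k$ norm at most $2q^{-1/5}$. Hence
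\begin{equation}\label{thetak}
\|\E\,\theta_v^{\otimes k}\|_{\rm op}\le(k!)^3(2q^{-1/5})^k\le q^{-k/6}.
\end{equation}

Fix the gates outside $O\cup Q$. By \eqref{theta}, we can write $\trho[O,Q]=\tr_O\big(\Xi\bigotimes_{v\in O}\theta_v\big)$. Here $\Xi$ is a deterministic positive semidefinite operator, acting on the kept legs and on three legs of each gate in $O$, and $\tr\Xi=Z_{O\cup Q}$. Let $\mathsf F$ swap $k$ copies of the kept legs in pairs. Then
\[
\E_O|\trho[O,Q]|^k=\tr\Big(\Xi^{\otimes k}\Big(\mathsf F\otimes\bigotimes_{v\in O}\E\,\theta_v^{\otimes k}\Big)\Big)\le Z_{O\cup Q}^k\,q^{-k|O|/6},
\]
by \eqref{thetak}. \qed

\subsubsection{Proof of Lemma \ref{lem:peierls}}

The difference in \eqref{decouple} equals $\mathcal M/(ZZ')$, where
\begin{equation}\label{twocopy}
\mathcal M=\trho_{\cA\cB}\,Z'-\trho'_\cA\otimes\trho_\cB .
\end{equation}
Each term involves one copy of the network with $b$ and one with $b'$. Thus $\mathcal M$ is multilinear in the operators $\Phi_v\otimes\Phi_v$.

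\emph{Step 1: cancellation.} At each gate of the slab write
\[
\Phi_v\otimes\Phi_v=I\otimes I+(\Phi_v\otimes\Phi_v-I\otimes I),
\]
and expand. Call $v$ \emph{closed} if the first summand is chosen, and \emph{open} otherwise. This gives $\mathcal M=\sum_\sigma\mathcal M(\sigma)$, summed over configurations of open and closed gates.

A closed gate disconnects its four legs. So each term of $\mathcal M(\sigma)$ factorizes over the connected components formed by $a$, the top tensors and the open gates. Suppose that no open path joins an input leg of the slab to an output leg. Then the component of $a$ does not contain the top tensors, and it is symmetric under exchanging the two copies. This exchange turns the first term of \eqref{twocopy} into the second. Hence $\mathcal M(\sigma)=0$ unless $\sigma$ has an open crossing.

\emph{Step 2: contours.} Consider the graph whose vertices are the gates of the slab and whose edges are the contracted legs between them. Add a vertex at the end of each leg of the hole, declare these vertices closed, and join consecutive ones by edges. The resulting graph is connected and planar. Its degrees are at most $4$, its bounded faces have at most $5$ edges, and its diameter is at most $CL$. Let $o$ be the first vertex of the hole.

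A \emph{boundary vertex} is an open vertex with a closed neighbour. Link two boundary vertices if their distance is at most $2$, and call the resulting components \emph{contours}. Call a set $\kappa$ of vertices \emph{large} if it is connected by steps of length at most $2$ and
\begin{equation}\label{large}
|\kappa|\ge h/4,\qquad\operatorname{dist}(\kappa,o)\le C|\kappa| .
\end{equation}
There are at most $C^m$ large sets of size $m$. We claim that a configuration with an open crossing has a large contour.

Let $\mathcal C$ be the open cluster of the crossing, and let $\mathcal D$ be the component of its complement that contains the hole. Let $\Delta$ be the set of edges leaving $\mathcal D$. Each of them joins a closed vertex to $\mathcal C$. Both $\mathcal D$ and its complement are connected, so $\Delta$ corresponds to a simple cycle of the dual graph. This cycle visits the outer face at most once. The edges of $\Delta$ can therefore be listed so that consecutive ones share a bounded face. Their open endpoints then lie in a single contour $\kappa$, and $|\kappa|\ge|\Delta|/4$.

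If $|\Delta|\ge L$, then \eqref{large} holds. Suppose that $|\Delta|<L$. The gates of each complete factor form a path, and this path meets $\mathcal C$. One of the last $|\Delta|+1$ such paths contains no edge of $\Delta$, so it lies outside $\mathcal D$. From each vertex of the hole, follow the wire of its site back to that path. These $h$ routes are edge-disjoint and have length at most $C|\Delta|$. Each must contain an edge of $\Delta$. This proves \eqref{large}.

\emph{Step 3: the cost of a family of contours.} Let $\mathcal F$ be a family of disjoint large sets of total size $m$. Let $\mathcal M(\mathcal F)$ be the sum of $\mathcal M(\sigma)$ over those $\sigma$ in which every member of $\mathcal F$ is a contour. This condition involves only the set $R$ of gates within distance $3$ of $\bigcup\mathcal F$. By \eqref{large}, adding paths to the hole enlarges $R$ to an anchored set $S$ with $|S|\le Cm$.

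Fix one of the at most $2^{|R|}$ permitted configurations on $R$. Summing over the other gates restores $\Phi_v\otimes\Phi_v$ on them. At each gate of $\bigcup\mathcal F$, put $\Theta_v=\Phi_v-I$ and write
\[
\Phi_v\otimes\Phi_v-I\otimes I=\Theta_v\otimes I+I\otimes\Theta_v+\Theta_v\otimes\Theta_v .
\]
At the other open gates of $R$, separate the two summands on the left. We obtain at most $2\cdot3^{|R|}$ tensor products of a marginal of $\trho[O,Q]$ with a marginal of $\trho'[O',Q']$. In each of them $|O|+|O'|\ge m$. Every gate of $O\cup O'$ has a closed neighbour, so Lemma~\ref{lem:moments}(2) applies to both marginals.

By Jensen's inequality and Lemma~\ref{lem:moments}(1),
\[
\|Z_{O\cup Q}\|_{k,S}\le\|Z\|_{k,S}\le2^{|S|}Z_S,\qquad\|1/Z\|_{k,S}\le2^{|S|}/Z_S,
\]
and the same holds with primes. H\"older's inequality with four factors gives
\[
\big\|\,|\mathcal M(\mathcal F)|/(ZZ')\,\big\|_{k/4,S}\le(Cq^{-1/6})^m,
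\]
whatever the gates outside $S$ may be. By the Cauchy--Schwarz inequality and tameness, the same bound holds for the norm $\|\cdot\|_{k/8;w}$, with a larger $C$.

\emph{Step 4: summation.} By Steps 1 and 2 and inclusion--exclusion,
\[
\mathcal M=\sum_{\mathcal F\ne\emptyset}(-1)^{|\mathcal F|+1}\mathcal M(\mathcal F).
\]
For large $q$, the left side of \eqref{decouple} is therefore at most
\[
\prod_{\kappa\text{ large}}\big(1+(Cq^{-1/6})^{|\kappa|}\big)-1\le\exp\Big(\sum_{m\ge h/4}(C'q^{-1/6})^m\Big)-1\le q^{-h/30}.
\]

\emph{Step 5: the remaining assertions.} Suppose that $a=I$ and $h=L$. Expand the single copy $\trho_\cA$, with open gates carrying $\Theta_v$. Add an open vertex at the end of each input leg, and join consecutive ones by edges. Let $\mathcal C$ be the cluster of these vertices. The cut $\Delta$ now meets all $L$ wires, so every configuration has a large contour. If one of the added vertices has a closed neighbour, the corresponding leg of $\cA$ splits off in the state $I/q$. This gives a factor $q^{-1/2}$ in the Hilbert--Schmidt norm, compared with tracing that leg. So every boundary vertex again contributes a factor at most $q^{-1/6}$, and Steps 3 and 4 apply unchanged.

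We have used only (A3) and the invariance of $T$ under $U(q)^4$. Both are symmetric in the four legs, and the order of the two layers in \eqref{brick} played no role. Hence inputs and outputs may be interchanged. \qed

\subsection{Proof of Proposition \ref{prop:glue}}

We may assume that $F$ is Lipschitz. Fix $\ell\ge2$. Two-site unitaries are exactly universal \cite{BB}. Hence there is an $\ell'$ such that every unitary on $\ell$ consecutive sites is a product of $\ell'$ brickwork factors of unitary gates acting within those sites. For $L\ge\ell'$ write
\[
\Pi_{3L}=W^+W^0W^-,\qquad W^-=\Pi_L,\quad W^0=\Pi_{L+\ell',L},\quad W^+=\Pi_{3L,L+\ell'} .
\]
A \emph{box} is the set of gates of $W^0$ that touch a given interval of $\ell$ sites in the interior of the chain. Choose $J$ boxes that are translates of each other, with at least six sites between their intervals, such that $J\to\infty$ as $L\to\infty$.

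Let $\mu$ be the product law of the gates of a box. Contracting these gates with each other gives the \emph{box tensor} $\mathcal T$. Under $\mu$, the covariance $\E\,\mathcal T\mathcal T^*$ is a multiple of the identity.

By (A1) and (A2), the support of the gate law contains $\lambda U(q^2)$ for some $\lambda>0$. Define a second law $\mu^0$ on the gates of a box as follows. Each gate that straddles an end of the interval is $\lambda$ times an independent Haar unitary $u_i$ on its outer site, and acts trivially on its inner site. The other gates are $\lambda$ times unitaries, chosen measurably so that their product is an independent Haar unitary $U$ on the $\ell$ sites. The support of $\mu^0$ is a compact subset of the support of $\mu$. Under $\mu^0$,
\begin{equation}\label{planted}
\mathcal T=\text{const}\cdot U\otimes u_1\otimes u_2\otimes\cdots,
\end{equation}
whose covariance is again a multiple of the identity.

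\emph{Step 1: one box may be planted.} Cover the support of $\mu^0$ by finitely many balls of radius $\eta$ centred in it. Sample from $\mu^0$, and then resample from $\mu$ conditioned on the first ball containing the sample. The resulting law $\mu^\eta$ has a bounded density $f$ with respect to $\mu$. It is coupled to $\mu^0$ within distance $2\eta$.

For $\eta\ge0$, define $\Q_j^\eta$ in the same way as $\Q$, but with $\mu$ replaced by $\mu^\eta$ in the $j$th box. Let $f_j$ be $f$ evaluated on that box. For $\eta>0$ we have $d\Q_j^\eta/d\Q=f_j/\E_\Q f_j$.

Under $\Q$, the boxes are independent, each with density proportional to $|\mathcal T|^{2\nu}$ with respect to $\mu$. Indeed, integrating out all other gates disconnects the boxes from each other and from $a$ and $b$. The variables $f_j$ are therefore independent, identically distributed and bounded, with a law that does not depend on $L$. It follows that
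\begin{equation}\label{tv}
\Big\|\Q-\frac1J\sum_{j=1}^J\Q_j^\eta\Big\|_{\rm TV}\le C_{\ell,\eta,G}\,J^{-1/2}\to0 .
\end{equation}

\emph{Step 2: the limit $\eta\to0$.} Given the gates outside the $j$th box, the matrix $A=b\,\Pi_{3L}\,a$ is a linear function $\mathcal L(\mathcal T)$. The dimension of $\mathcal T$ does not depend on $L$. In the coupling above,
\[
|A^\eta-A^0|\le C_{\ell,G}\,\eta\,|\mathcal L|,\qquad\E_{\mu^0}|A^0|^2=c_{\ell,G}|\mathcal L|^2 .
\]
Moreover, $\mu^0(|A^0|\le\delta|\mathcal L|)\to0$ as $\delta\to0$, uniformly in $\mathcal L\ne0$. To see this, note that $|A^0|^2/|\mathcal L|^2=\mathcal T^*[\mathcal L]\mathcal T$, where $[\mathcal L]$ ranges over a fixed compact set. For each $[\mathcal L]$ this is a nonzero real-analytic function of the unitaries in \eqref{planted}, so it vanishes only on a null set. Compactness then gives uniformity.

These bounds imply, for both values of $\nu$, that
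\[
\E_{\Q_j^\eta}F([A])-\E_{\Q_j^0}F([A])\to0\qquad(\eta\to0),
\]
uniformly in $L,j,a,b$. By \eqref{tv}, it remains to show that
\begin{equation}\label{remains}
\lim_{\ell\to\infty}\limsup_{L\to\infty}\max_j\big|\E_{\Q_j^0}F([A])-\cK_{[b]}F([a])\big|=0 .
\end{equation}

\emph{Step 3: the environment of the Haar gate.} Under $\Q_j^0$, delete $U$ and trace its $2\ell$ legs. Let $\cA$ be the column legs of $a$, and $\cB$ the row legs of $b$. Let $Z$ and $\rho_{\cA\cB}$ belong to this network. Its remaining random tensors have density proportional to $Z^\nu$.

Apply Lemma~\ref{lem:peierls} to the slab $W^-$, conditionally on everything else. The hole consists of the $\ell$ legs that entered $U$. For the second top tensor take the identity, with all its outputs traced. We obtain
\[
\E_{\Q_j^0}\big|\rho_{\cA\cB}-[W^-a]\otimes\rho_\cB\big|\le q^{-\ell/30},\qquad\E_{\Q_j^0}\big|\rho_\cA-[W^-a]\big|\le q^{-\ell/30},
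\]
where the second bound is the case in which $\cB$ is traced. The reflected lemma, applied to the first $L$ factors of $W^+$, gives in the same way
\[
\E_{\Q_j^0}\big|\rho_\cB-[(bW^+)^*]\big|\le q^{-\ell/30}.
\]
The pair $(W^-,W^+)$ has the same law under $\Q_j^0$ as under $\Q$, because the box tensor has scalar covariance under both $\mu$ and $\mu^0$. By \eqref{gluehyp}, therefore,
\begin{equation}\label{env}
\limsup_{L\to\infty}\max_j\E_{\Q_j^0}\Big(\big|\rho_{\cA\cB}-[a]\otimes[b^*]\big|+\big|\rho_\cA-[a]\big|\Big)\le3q^{-\ell/30}.
\end{equation}

\emph{Step 4: integration over the Haar gate.} Fix everything except $U$. Then $A$ is linear in $U$. Rescale it so that $|A|^2$ has Haar mean one. Its covariance is then $\rho_{\cA\cB}$, and the conditional expectation of $F([A])$ is
\begin{equation}\label{haarint}
\int|A|^{2\nu}F([A])\,dU .
\end{equation}
Let $D=q^\ell$, and let $\Phi_U$ be the rank-one operator formed from the tensor $\sqrt D\,U$. For fixed $r$, Weingarten's formula \cite{CS} reads
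\[
\E\,\Phi_U^{\otimes r}=\sum_{\pi,\pi'\in S_r}\big(\delta_{\pi\pi'}+O_r(D^{-1})\big)\,\pi\otimes\pi' .
\]
Without the error terms, this is Wick's formula for a Gaussian tensor. So for each Hermitian $d\times d$ matrix $B$, the $r$th moment of $\tr(BA^*A)$ changes by $O_{r,B}(D^{-1})$ if $A$ is replaced by a complex Gaussian matrix with covariance $\rho_{\cA\cB}$.

For that Gaussian matrix, the $r$th cumulant of $\tr(BA^*A)$ is
\[
(r-1)!\,\tr\big((B\otimes I)\rho_{\cA\cB}\big)^r .
\]
For $r=1$ this depends only on $\rho_\cA$. For $r\ge2$ it is Lipschitz in the state $\rho_{\cA\cB}$ for the Hilbert--Schmidt norm, with a constant independent of the dimension. If $\rho_{\cA\cB}=[a]\otimes[b^*]$, these are the cumulants of $\tr(BY)$, with $Y$ as in \eqref{markov} for $y=[a]$ and $\omega=[b]$.

The matrices $Y$ have uniformly exponential tails, so their subsequential limits are determined by their moments. By \eqref{env}, the Prokhorov distance between the laws of $A^*A$ and $Y$ thus tends to zero in probability, as $L\to\infty$ and then $\ell\to\infty$. The bounds \eqref{trY} and the convergence of second moments allow us to replace \eqref{haarint} by $\cK_{[b]}F([a])$. This proves \eqref{remains}. \qed

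\subsection{Proof of Proposition \ref{prop:time}}

\subsubsection{The Born rule}\label{sec:bornbound}

Consider a \emph{staircase} $g=G_{L-1}\cdots G_2G_1$ of independent gates. We first show that, for orthonormal vectors $\psi_1,\psi_2$,
\begin{equation}\label{stair}
\E_0|\psi_1^*g^*g\psi_2|^2\ge c_G(2q)^{-L}
\end{equation}
with some $c_G>0$.

For a two-site operator $\delta$, let $\mathcal E(\delta)=\tr_1(G\delta G^*)$, the trace being over the first site. By (A1) and Schur's lemma,
\[
\E|\mathcal E(\delta)|^2=\alpha|\delta_0|^2+\beta|\delta-\delta_0|^2,
\]
where $\delta_0$ is the scalar part of $\delta$. Put $m_2=\E(\tr G^*G)^2\ge q^4$. The matrix $\mathcal E(I)$ is positive semidefinite, of size $q$ and trace $\tr G^*G$. Hence $m_2q^{-3}\le\alpha\le m_2q^{-2}$. The Choi matrix of $\mathcal E$ has the same trace and rank at most $q$. Its mean squared norm is $\alpha+(q^4-1)\beta$, which is therefore at least $m_2/q$. It follows that $\min(\alpha,\beta)\ge1/(2q)$. The bound $\E|\mathcal E(\delta)|^2\ge|\delta|^2/(2q)$ persists when $\mathcal E$ is tensored with the identity map on other sites.

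Start from $\psi_2\psi_1^*$ and apply this bound to $G_1,\dots,G_{L-2}$ in turn. The result is a two-site operator $\delta$ with $\E|\delta|^2\ge(2q)^{-L}$, and $\psi_1^*g^*g\psi_2=\tr(G_{L-1}^*G_{L-1}\delta)$. By Schur's lemma and (A2), the form $\delta\mapsto\E|\tr(G^*G\delta)|^2$ is positive definite. This proves \eqref{stair}.

Number the single layers of the circuit by $n=1,2,\dots$, so that gates occupy the positions $(x,n)$ with $x\equiv n$ modulo $2$. For $j\ge0$, the gates with $n-x\le2j$ can be applied before all the others. Let $\Pi^{(j)}$ be their product. Then $\Pi^{(j+1)}=g\Pi^{(j)}$ with a new staircase $g$. Under $\PP_1$, the state $[\Pi]$ is a martingale as gates are added, because $\E\,G^*G=I$. In particular the purity is a submartingale.

Suppose that $P(\Pi^{(j)})\le\frac12$. The two largest eigenvalues of $[\Pi^{(j)}]$ then satisfy $p_1p_2\ge1/(4N^2)$. Let $\psi_1,\psi_2$ be the corresponding left singular vectors. Put $\chi=\psi_1^*g^*g\psi_2$ and $z=|g\Pi^{(j)}|^2/|\Pi^{(j)}|^2$. In an eigenbasis of $[\Pi^{(j)}]$, the martingale increment has the entry $\sqrt{p_1p_2}\,\chi/z$. The conditional mean increase of the purity is therefore at least
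\[
p_1p_2\,\E_0\frac{|\chi|^2}z\ge p_1p_2\frac{(\E_0|\chi|^2)^2}{\E_0[|\chi|^2z]}\ge\frac{c_G^2(2q)^{-2L}}{4N^2\,8^L}\ge N^{-5}
\]
for $q>32$ and large $L$. For the denominator we used $|\chi|^2\le|g\psi_1|^2|g\psi_2|^2$, H\"older's inequality and Lemma~\ref{lem:moments}(1).

The purity is at most one, so $\sum_j\PP_1\big(P(\Pi^{(j)})\le\frac12\big)\le N^5$. Some $j\le N^6$ thus has $\E_1P(\Pi^{(j)})\ge\frac12(1-N^{-1})$. For $t=N^6+L$, the product $\Pi_t$ contains all the gates of $\Pi^{(j)}$, so its mean purity satisfies the same bound. Hence $\PP_1(P(\Pi_t)\ge\frac18)\ge\frac14$, and $t_{1/8}\le N^7$. \qed

\subsubsection{Independent Ginibre gates}\label{sec:iidbound}

Under $\PP_0$ the state is no longer a martingale. We show instead that doubling the length of the circuit multiplies the mean purity by a fixed factor, for as long as the purity is small.

\emph{Step 1: a dyadic family of networks.} Let $r=\lceil3\log N\rceil$ and $T_0=2^r(L+1)$. For $0<i<2^r$, mark the gate $G_1$ of factor number $i(L+1)$, and give it the index $i$. Each marked gate is preceded by $L$ factors that contain no marked gate.

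Let $\mathcal I=[i,i']\subset[0,2^r]$ be a dyadic interval of length at least one. From the network of $\Pi_{T_0}$, remove the gates indexed by the midpoints of the dyadic intervals strictly containing $\mathcal I$. Keep all the legs that become free. Let $\cA$ consist of the input legs and the legs freed at indices $\le i$. Let $\cB$ consist of the output legs and the legs freed at indices $\ge i'$. The network is now a matrix $A_{\mathcal I}$ from $\cA$ to $\cB$, and $A_{[0,2^r]}$ is a multiple of $\Pi_{T_0}$. Each $A_{\mathcal I}$ factors through $\C^N$, so
\begin{equation}\label{leaf}
P_{\mathcal I}:=P(A_{\mathcal I})\ge1/N .
\end{equation}

Suppose that $\mathcal I$ has halves $\mathcal I',\mathcal I''$, and let $v$ be the gate at its midpoint. Given the other gates, $A_{\mathcal I}=\sum_\alpha g_\alpha A_\alpha$, where the $g_\alpha$ are the standard Gaussian entries of $T_v$. Normalize so that $\sum_\alpha|A_\alpha|^2=1$. The covariance $\rho_{\cA\cB}$ of $A_{\mathcal I}$ is the state of the network in which $v$ is deleted and its legs are traced. Its marginals are
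\[
\rho_\cA=\sum_\alpha A_\alpha^*A_\alpha=[A_{\mathcal I'}],\qquad\rho_\cB=\sum_\alpha A_\alpha A_\alpha^*=[A_{\mathcal I''}^*].
\]
Put $x=\tr(A_{\mathcal I}^*A_{\mathcal I})^2$, $z=|A_{\mathcal I}|^2$ and $w=P_{\mathcal I'}+P_{\mathcal I''}$. Wick's formula gives
\[
\E_vx=w,\qquad\E_v(z-1)^2=|\rho_{\cA\cB}|^2 .
\]
We recall that a polynomial $f$ of degree $n$ in Gaussian variables satisfies $\|f\|_4\le C^n\|f\|_1$ \cite[Chapter 5]{Janson}. Since $z^{-2}\ge1-2(z-1)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{double}
\E_vP_{\mathcal I}=\E_v[x/z^2]\ge w\,\big(1-C|\rho_{\cA\cB}|\big).
\end{equation}

\emph{Step 2: doubling.} Apply Lemma~\ref{lem:peierls} to the $L$ factors before $v$, with the two input legs of $v$ as the hole and with $b'=b$. We check that $w$ is tame. We have $w=f/Z^2$, where $f=|\trho_\cA|^2+|\trho_\cB|^2$ is a nonnegative polynomial of degree $4|S|$ in the gates of any set $S$. With all norms taken over an anchored set $S$,
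\[
\|w\|_2\le\|f\|_4\,\|1/Z\|_8^2,\qquad\|f\|_1^2\le\|w\|_1\,\|f\|_2\,\|Z\|_4^2 .
\]
By Lemma~\ref{lem:moments}(1), $\|w\|_2\le\Lambda^{|S|}\|w\|_1$ with an absolute constant. This is our choice of $\Lambda$.

Since $|\rho_\cA\otimes\rho_\cB|\le w$, the bounds \eqref{decouple} and \eqref{double} give
\[
\E P_{\mathcal I}\ge(1-Cq^{-1/15})\,\E w-C\,\E w^2\ge\tfrac78\E w-C\,\E w^2 .
\]
Suppose that $C\,\E w^2\le\frac18\E w$ for every $\mathcal I$. Then \eqref{leaf} gives $\E P(\Pi_{T_0})\ge(3/2)^r/N>1$, which is impossible. So $\E w^2\ge c\,\E w$ for some $\mathcal I$. As $2/N\le w\le2$, this implies $\PP_0(w>c/2)\ge c/(4N)$. Finally, $p_1\ge P$. Hence there are a dyadic interval $\mathcal J$ and an absolute $c_0>0$ with
\[
\PP_0\big(p_1(A_{\mathcal J})\ge c_0\big)\ge c_0/N .
\]

\emph{Step 3: restoring the removed gates.} In the notation of Step 1, let $e$ be a top unit eigenvector of $\rho_\cA$, with eigenvalue $p_1(A_{\mathcal I'})$. Then
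\[
|A_{\mathcal I}e|^2-p_1(A_{\mathcal I'})\,|A_{\mathcal I}|^2
\]
is a centred quadratic polynomial in the $g_\alpha$. By the moment comparison recalled above, it is nonnegative with probability at least $c$. On that event $p_1(A_{\mathcal I})\ge p_1(A_{\mathcal I'})$. The same argument applies to $\mathcal I''$. Restoring at most $r$ gates, one at a time, we find an absolute $C_0$ with
\begin{equation}\label{rare}
\PP_0\big(p_1(\Pi_{T_0})\ge c_0\big)\ge N^{-C_0},\qquad T_0+3L\le N^{C_0}.
\end{equation}

\emph{Step 4: conclusion.} Put $C_1=\max(7,\lceil3C_0\rceil)$, which does not depend on $k$. After the first $L$ factors, let buffers of length $3L$ alternate with blocks of length $T_0$. Let $b$ be the first block with $p_1(b)\ge c_0$, and let $\sigma$ be the time at which it ends. By \eqref{rare}, $\sigma\le N^{C_1}$ with probability tending to one.

Condition on all the blocks. By Proposition~\ref{prop:slow} and a union bound, Proposition~\ref{prop:glue} applies to the buffer before $b$. So $[\Pi_\sigma V]$ is asymptotically distributed as $Y/\tr Y$ in \eqref{markov}, with $\omega=[b]$ and some random state $y$. The largest eigenvalue of $Y$ is at least $c_0\,g^*yg$, for a standard Gaussian vector $g$. By \eqref{trY}, which also applies to $g^*yg$, there is an absolute $c_2>0$ such that
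\[
\PP_0\big(p_1(\Pi_\sigma V)\ge c_2\big)\ge\tfrac34-o(1)
\]
for every $d$. The time $\sigma$ is independent of $V$. Taking $d$ large in Claim~\ref{cl:sketch}, we get $P(\Pi_\sigma)\ge c_2^2/4$ with probability at least $\frac12$. The proposition follows with $\epsilon_0=\min(\frac18,c_2^2/4)$. \qed

\subsection{Proof of Proposition \ref{prop:examples}}

Call a positive random variable \emph{good} if it is within $C_kq^{-1/4}$ of $1$ in $L^k$, and its inverse has $L^{2k}$ norm at most $C_k$. Its inverse then has $L^k$ norm $1+o(1)$ as $q\to\infty$. Convex combinations of good variables are good. A product of at most three variables, each good conditionally on the preceding ones, satisfies the bounds in (A3) for large $q$.

Properties (A1) and (A2) are immediate in both examples. For the Ginibre gate, $\zeta$ is the average of $q$ independent standard exponentials, which is good.

Next consider a Haar gate $U$. By symmetry, we may assume that the uncontracted leg is an output. We have $\E\zeta=1$, and $\sqrt\zeta$ is a $\sqrt q$-Lipschitz function of $U$. Concentration on $U(q^2)$ \cite[Chapter 5]{Meckes} gives $\|\zeta-1\|_k\le C_kq^{-1/2}$.

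For the inverse moment, view $\phi$ as a $q\times q^2$ matrix. By right invariance we may assume that it is supported on $q$ columns. Any $r=2k+1$ coordinates of $T\phi$ are then linear in an $rq\times q$ corner $D$ of $U$. This corner has density proportional to $\det(I-D^*D)^{q^2-rq-q}$ on the set of contractions \cite[Chapter 2]{Meckes}, which is log-concave for $q>r$. The $r$ coordinates thus form an isotropic log-concave vector in $\C^r$, whose density is at most $C_r$. So the average of their squared moduli has a bounded inverse moment of order $2k$. Averaging over the choice of coordinates shows that $\zeta$ is good.

Finally, consider $A=uBu'$, and let $\sigma_i$ be its singular values. For a unit vector $e$, both $|Ae|^2$ and $|A^{\mathsf T}e|^2$ have the law of
\[
\frac{\sum_i(\sigma_i^2/q)|g_i|^2}{q^{-1}\sum_i|g_i|^2},
\]
with independent standard Gaussians $g_i$. By \eqref{kraus}, the weights $\sigma_i^2/q$ sum to one and are at most $q^{-1/2}$. The numerator is therefore a convex combination of averages of $\lfloor\sqrt q\rfloor$ independent exponentials, and the ratio is good.

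Now let $G=(A\otimes A')U$. First apply to $\phi$ those of $A,A'$ that lie on contracted legs. Then contract with $U$. Then apply the remaining one of $A,A'$, if there is one. This writes $\zeta$ as a product of three conditionally good variables. \qed

\section{Further discussion}\label{sec:discuss}

\subsection{Away from the critical regime}

The scale $N_*$ separates a regime in which no singular value is dominant from one in which the product has approximately rank one.

\begin{thm}\label{thm:offcritical}
In the setting of Theorem~\ref{thm:iid} or Theorem~\ref{thm:born}, the following limits hold in probability as $L\to\infty$.
\begin{enumerate}
\item If $M\ge L$ and $M/N_*\to0$, then $p_1(\Pi_M)\to0$.
\item If $M/N_*\to\infty$, then $p_1(\Pi_M)\to1$.
\end{enumerate}
\end{thm}

\begin{proof}
In case (1), the limit \eqref{sketchlimit} gives $[\Pi_MV]\to I/d$ for every $d$. Claim~\ref{cl:sketch} completes the proof.

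For (2), we first show that the limit in \eqref{main} has $p_1\to1$ as $\gamma\to\infty$. Take $d=2$ in \eqref{sde}. By It\^o's formula,
\[
\log\det R_\gamma=\tfrac12\tr H_\gamma-\gamma,\qquad\log|R_\gamma e_1|^2=B_\gamma-\gamma/2,
\]
with a standard Brownian motion $B$. Hence $\sqrt{\det[R_\gamma]}=\det R_\gamma/|R_\gamma|^2$ tends to zero in probability for $\nu=0$. For $\nu=1$ its mean is $\frac12\E\det R_\gamma=\frac12e^{-3\gamma/4}$, so the same is true.

On the other hand, $[R_\gamma]$ is distributed as the normalization of $\sum_jp_jg_jg_j^*$. Given $p$, the vectors $g_j\in\C^2$ have a density of second moment at most $2$ with respect to the Gaussian law. If $p_1\le1-\delta$ with $\delta\le\frac12$, then $p$ is majorized by $(1-\delta,\delta)$. By concavity, the Gaussian mean of $\log\det\sum_jp_jg_jg_j^*$ is then at least $\log\delta-C$, so the normalized determinant is bounded away from zero in probability. Hence $p_1\to1$.

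Now suppose that $M/N_*\to\infty$. Let $b$ be the product of the last $\lfloor\gamma N_*\rfloor$ factors, and use the preceding $3L$ factors as a buffer. Only $6L$ instances of \eqref{slow} are needed to verify \eqref{gluehyp}, so Proposition~\ref{prop:glue} applies however large $M$ is. By stationarity and the preceding paragraph, $p_1(b)$ is close to one with high probability when $\gamma$ is large. By \eqref{markov} and \eqref{trY}, the same then holds for $p_1(\Pi_MV)$, uniformly in $d$. Claim~\ref{cl:sketch} completes the proof.
\end{proof}

\subsection{Open questions}

\begin{que}
The conjecture of \cite{DLNZ} concerns the whole weakly monitored phase. Our theorems need $q\ge q_0$, and \eqref{kraus} excludes rank-one measurements of a site. Does Theorem~\ref{thm:born} hold for qubits measured projectively at a small rate?
\end{que}

\begin{que}
Does Theorem~\ref{thm:iid} hold for every admissible gate? The Gaussian law enters its proof only through Proposition~\ref{prop:time}. It would be enough to prove that proposition for all admissible gates under $\PP_0$.
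\end{que}

\begin{que}
Does $L^{-1}\log N_*$ converge? For Ginibre gates, do the Lyapunov exponents $\lambda_j=\lim_{M\to\infty}\lambda_{j,M}$ satisfy $2N_*(\lambda_1-\lambda_j)\to j-1$ as $L\to\infty$?
\end{que}

\end{document}
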